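\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\SS{{\mathcal S}}
\def\TT{{\mathcal T}}
\def\e{\varepsilon}
\def\one{{\mathbf 1}}
\def\ms{\medskip}
\def\no{\noindent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle_T}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Strong multiplicity one with uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bring to $L$-functions the spectral gap method by which Makarov and Poltoratski treated uncertain spectral data for Schr\"odinger operators. We prove the strong multiplicity one conjecture for the Selberg class: two functions whose coefficients agree at all but finitely many primes are identical. Nothing is assumed at the squares of primes. The prime coefficients may in fact be known only approximately. For functions of degree at most $d$, we allow errors of size $p^{-1/2+1/(2d)-\e}$ at all primes, together with arbitrary errors at $O(x^{1/2-\e})$ of the primes up to $x$. The last section contains an example and some open problems.
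\end{abstract}

\maketitle

\section{Introduction}

\no This paper concerns a uniqueness problem for $L$-functions and its relation to the Gap Problem of Harmonic Analysis. An $L$-function carries two sets of data, the Euler factors and the zeros. They are related in much the same way as the potential and the spectrum of a differential operator. In both settings one wants to know how much of the data can be withheld, or given imprecisely, without losing uniqueness.

\ms\no For automorphic $L$-functions the basic answer is the strong multiplicity one theorem, see \cite{JS}. Selberg \cite{Se} proposed to study $L$-functions through their analytic properties alone. His class $\SS$ consists of the Dirichlet series $F(s)=\sum a_F(n)n^{-s}$ with an analytic continuation, a functional equation, an Euler product and the Ramanujan bound. The \emph{strong multiplicity one conjecture} for $\SS$ is the following statement:
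$$\text{if }F,G\in\SS\text{ and }a_F(p)=a_G(p)\text{ for all but finitely many primes }p,\text{ then }F=G.$$
We refer to \cite{Pe, So} for background. Rankin--Selberg convolutions are not available in $\SS$. Moreover, the axioms impose no algebraic relation between $a_F(p)$ and $a_F(p^2)$. Thus the hypothesis does not supply even one complete Euler factor.

\ms\no M.~R.~Murty and V.~K.~Murty \cite{MM} proved the statement in 1994 under the extra assumption that $a_F(p^2)=a_G(p^2)$ for all but finitely many $p$. Kaczorowski and Perelli \cite{KP} required only that $a_F(p^2)-a_G(p^2)$ be bounded on average, which covers polynomial Euler products. Soundararajan \cite{So} allowed $O(x^{1/2-\delta})$ exceptional primes up to $x$. He also relaxed the condition at the squares to one only slightly stronger than what the axioms give, see Theorem \ref{tSound}. Further results that use information on the squares of primes or on the zeros are due to M.~Farmer \cite{Fa}. For polynomial Euler products, D.~Farmer, Pitale, Ryan and Schmidt \cite{FPRS} replaced the equality at primes by agreement up to about $p^{-1/2}$ in mean square. To our knowledge the conjecture itself has remained open.

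\ms\no The obstacle in \cite{So} is a form of the uncertainty principle. The explicit formula is applied there to a compactly supported test function. By Ingham's theorem \cite{In}, the Fourier transform of such a function can decay almost exponentially, but not exponentially. The extra condition at the squares makes up for this loss.

\ms\no Our approach comes from the paper of Makarov and Poltoratski \cite{MP} on Borg's two-spectra theorem. They show that two potentials agree on an initial interval exactly when the difference of the spectral measures, or equivalently of the Krein spectral shift functions, has a spectral gap. Uniqueness from uncertain data then becomes a question about the length of a gap compared with the density of the spectrum. The spectral shift takes values in $\pi\Z$, and exponentiation connects it with the Weyl function.

\ms\no We follow the same plan. Given $F$ and $G$, we correct the Euler product of $G$ so that it agrees with that of $F$ up to a point $X$. The difference of the two functions then has a spectral gap of length $\log X$. At height $T$, a function of degree $d$ occupies a band of frequencies of length $d\log T$. For $X=T^D$ with $D>d$ the gap is longer than the band. We show that this forces a truncated spectral shift to stay close to $\pi\Z$ on a positive proportion of the line. On the other hand, the truncated shift contains independent real-analytic contributions from different primes, and it cannot concentrate in this way unless $F=G$.

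\ms\no The gap theorems used in \cite{MP} do not apply directly, because the zeros need not lie on a line and their density is unbounded. We replace them by an inequality at a finite height, Theorem \ref{tGap}. Its proof uses subharmonic functions instead of test functions, and it needs no information on the zeros.

\ms\no The main result, Theorem \ref{tMain}, proves the conjecture and gives an explicit amount of admissible uncertainty. If $F$ and $G$ have degree at most $d$, $d\ge1$, and for some $D>d$
\begin{equation}\label{eIntro}
\sum_{j\ge1}\Biggl(\ \sum_{j^D\le p<(j+1)^D}\frac{|a_F(p)-a_G(p)|}{\sqrt p}\Biggr)^{2}<\infty,
\end{equation}
then $F=G$. In particular, the condition at the squares can be deleted from Soundararajan's theorem. Condition \eqref{eIntro} also holds if $a_F(p)-a_G(p)\ll p^{-1/2+1/(2d)-\e}$. It holds as well if the exceptional primes are evenly spaced and number $O(x^{1/2+1/(2d)-\e})$ up to $x$.

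\ms\no The contents of the sections are as follows.

\begin{itemize}
\item Section \ref{sClass} recalls the axioms of $\SS$ and the closest earlier result.
\item Section \ref{sMeans} estimates Poisson means of Dirichlet polynomials and disposes of the higher prime powers.
\item Section \ref{sShift} introduces the spectral shift of a pair of $L$-functions and its truncations.
\item Sections \ref{sSub} and \ref{sGap} are devoted to the gap inequality.
\item Section \ref{sEuler} produces a spectral gap from two Euler products, and Section \ref{sDist} shows that the truncated shift does not concentrate.
\item Section \ref{sMain} contains the main theorem, and Section \ref{sCor} its consequences.
\item Sections \ref{P1}--\ref{P3} present an example and several questions.
\end{itemize}

\section{Holomorphic functions in the Selberg class}

\subsection{The class and its coefficients}\label{sClass}

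We write $s=\sigma+it$, and $p$ always denotes a prime. A function $F$ belongs to $\SS$ if it satisfies the following four axioms.

\begin{itemize}
\item[(S1)] For $\sigma>1$ we have $F(s)=\sum a_F(n)n^{-s}$, where $a_F(1)=1$ and $a_F(n)\ll_\e n^\e$ for every $\e>0$.
\item[(S2)] For some integer $m\geq 0$, the function $(s-1)^mF(s)$ is entire of finite order.
\item[(S3)] There is a factor $\gamma_F(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)$, with $Q>0$, $\lambda_j>0$ and $\Re\mu_j\ge0$, such that $\Phi=\gamma_FF$ satisfies $\Phi(s)=\omega_F\overline{\Phi(1-\bar s)}$, where $|\omega_F|=1$.
\item[(S4)] For large $\sigma$ we have $\log F(s)=\sum b_F(n)n^{-s}$, where $b_F$ is supported on prime powers and $b_F(n)\ll n^{\nu}$ for some $\nu<1/2$.
\end{itemize}

\no The degree of $F$ is $d_F=2\sum\lambda_j$. We have $b_F(p)=a_F(p)$. More generally, $b_F(p^k)$ is a universal polynomial in $a_F(p),\dots,a_F(p^k)$. Hence
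\begin{equation}\label{eRam}
b_F(p^k)\ll_{k,\e}p^\e .
\end{equation}
The series in (S4) converges absolutely for $\sigma>3/2$. By the Phragm\'en--Lindel\"of principle, $(s-1)^mF(s)$ grows at most polynomially in every right half-plane.

\ms\no The factor $\gamma_F$ has no zeros or poles in $\sigma>0$. By Stirling's formula,
$$\Re\frac{\gamma_F'}{\gamma_F}(s)=\frac{d_F}2\log(2+|t|)+O(1),\qquad \frac14\le\sigma\le\frac34 .$$
Integrating in $\sigma$ and using (S3), we obtain
\begin{equation}\label{eFE}
|F(\tfrac12-y+it)|\ll(2+|t|)^{d_Fy}\,|F(\tfrac12+y+it)|,
\end{equation}
uniformly for $0\le y\le1/4$ and $t\in\R$.

\ms\no The following theorem is quoted for comparison and will not be used.

\begin{theorem}[Soundararajan, \cite{So}]\label{tSound}
Let $F,G\in\SS$. Suppose that $a_F(p)=a_G(p)$ outside a set containing $O(x^{1/2-\delta})$ primes up to $x$, for some $\delta>0$. Then $d_F=d_G$. If in addition
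$$\sum_{p\le e^x}\frac{|a_F(p^2)-a_G(p^2)|^2}{p}\log p\ll\exp\left(\frac{x}{\log x\,(\log\log x)^5}\right),$$
then $F=G$.
\end{theorem}

\no The axioms bound the last sum only by $O(e^{\e x})$.

\ms\no From now on we fix $F,G\in\SS$ and real numbers $D>d\ge1$ such that $d_F,d_G\le d$. We put
$$c_n=\frac{b_F(n)-b_G(n)}{\sqrt n}.$$
Thus $c_p=(a_F(p)-a_G(p))/\sqrt p$, and $F=G$ if and only if all $c_n$ vanish. Implied constants may depend on $F,G,d$ and $D$.

\subsection{Poisson means of Dirichlet polynomials}\label{sMeans}

For $T>0$ let
$$w_T(t)=\frac1\pi\,\frac{T}{T^2+t^2},\qquad d\Pi_T=w_T(t)\,dt,\qquad \av{u}=\int_\R u\,d\Pi_T .$$
Recall that $w_T*w_y=w_{T+y}$ and $\av{e^{i\lambda t}}=e^{-T|\lambda|}$. For $T\ge2$ we have
$$\av{\log(2+|t|)}=\log T+O(1).$$

\ms\no For $A\ge1$ and a sequence $z=\{z_n\}_{n\ge1}$ define the norm
$$[z]_A=\Biggl(\ \sum_{j\ge1}\Bigl(\sum_{j^A\le n<(j+1)^A}|z_n|\Bigr)^2\Biggr)^{1/2}.$$
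It is monotone in $|z_n|$. The norm $[z]_1$ is the usual $l^2$-norm, and
$$[z]_1\le[z]_A\le\sum|z_n|.$$
If $[z]_A<\infty$, then $[z\one_{n>T}]_A\to0$ as $T\to\infty$.

\ms\no Our first lemma is a version of Gallagher's mean value estimate \cite{Ga}.

\begin{lemma}\label{lMean}
If $A\ge1$, $T\ge1$, and $z$ is supported on $n\le T^A$, then
$$\av{\Bigl|\sum z_nn^{-it}\Bigr|^2}\le5\,[z]_A^2 .$$
\end{lemma}

\begin{proof}
The left-hand side equals $\sum_{m,n}z_m\bar z_ne^{-T|\log(n/m)|}$. Let $Z_j$ be the sum of $|z_n|$ over the $j$-th interval $[j^A,(j+1)^A)$. Suppose that $m$ lies in the $j$-th interval and $n\le T^A$ lies in the $k$-th, where $k>j$. Then $k\le T$, and therefore
$$T\log\frac nm\ge T\log\frac k{j+1}\ge T\,\frac{k-j-1}{k}\ge k-j-1 .$$
Hence the double sum is at most
$$\sum_jZ_j^2+2\sum_{l\ge0}e^{-l}\sum_jZ_jZ_{j+l+1}\le\Bigl(1+\frac{2e}{e-1}\Bigr)\sum_jZ_j^2\le5\,[z]_A^2. \qedhere$$
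\end{proof}

\no We split a polynomial of length $T^D$ at $n=T$ and apply the lemma with $A=1$ and with $A=D$. This gives
\begin{equation}\label{eSplit}
\av{\Bigl|\sum_{n\le T^D}z_nn^{-it}\Bigr|}\le\sqrt5\,\Bigl([z\one_{n\le T}]_1+[z\one_{T<n\le T^D}]_D\Bigr).
\end{equation}

\ms\no The next lemma explains why we need no hypothesis at the squares of primes. The series $\sum|c_{p^2}|$ may diverge, but the squares are far enough apart for our norm to be finite.

\begin{lemma}\label{lPowers}
Let $c'$ be the restriction of $c$ to the prime powers $p^k$ with $k\ge2$. Then $[c']_D<\infty$.
\end{lemma}

\begin{proof}
Let $\nu<1/2$ be an exponent for which (S4) holds for both functions. Choose $k_0\ge3$ with $k_0(1/2-\nu)>1$. The sum of $|c_{p^k}|$ over all $p$ and all $k>k_0$ converges by (S4). The sum over all $p$ and $3\le k\le k_0$ converges by \eqref{eRam}.

\ms\no It remains to treat $k=2$, where $|c_{p^2}|^2\ll p^{-2+\e}$. The interval $[j^D,(j+1)^D)$ contains $O(1+j^{D/2-1})$ squares. If $p^2$ is one of them, then $j\asymp p^{2/D}$. By the Cauchy--Schwarz inequality, the squared norm of this part of $c'$ is
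$$\ll\sum_p\bigl(1+p^{1-2/D}\bigr)p^{-2+\e},$$
which is finite for small $\e$.
\end{proof}

\subsection{The spectral shift of a pair}\label{sShift}

Let $\theta_F(t)$ be a continuous argument of $\omega_F^{-1/2}\gamma_F(\frac12+it)$. By (S3),
\begin{equation}\label{eHardy}
F(\tfrac12+it)=e^{-i\theta_F(t)}Z_F(t),\qquad Z_F(t)\in\R .
\end{equation}
Put $\theta=\theta_F-\theta_G$. Away from the zeros, the function
$$\theta(t)+\arg\frac FG(\tfrac12+it)$$
takes values in $\pi\Z$. It is our counterpart of the difference of two Krein spectral shift functions in \cite[Section 4.1]{MP}. Formally, its second term is $\Im\sum c_nn^{-it}$. We will work with the truncations
\begin{equation}\label{ePsi}
P_T(s)=\sum_{n\le T^D}\frac{b_F(n)-b_G(n)}{n^s},\qquad \psi_T(t)=\theta(t)+\Im P_T(\tfrac12+it).
\end{equation}
Note that $P_T(\frac12+it)=\sum_{n\le T^D}c_nn^{-it}$.

\ms\no The smooth term $\theta$ can resonate with at most one frequency.

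\begin{lemma}\label{lPhase}
Fix an integer $k\ge1$. For all real $\lambda$, with at most one exception,
$$\av{e^{i(2k\theta(t)+\lambda t)}}\to0\quad\text{as }T\to\infty .$$
\end{lemma}

\begin{proof}
By Stirling's formula, there is a real constant $\beta$ such that, as $|t|\to\infty$,
$$\theta'(t)=\frac{d_F-d_G}2\log|t|+\beta+O(1/|t|),\qquad \theta''(t)=O(1/|t|).$$
Put $\Omega(t)=2k\theta(t)+\lambda t$. Exclude the case where $d_F=d_G$ and $\lambda=-2k\beta$. Then there is $t_0\ge1$ such that $|\Omega'|$ is bounded below on $|t|\ge t_0$. The interval $[-t_0,t_0]$ contributes $O(1/T)$ to the mean. Integration by parts bounds the rest by a constant times
$$\frac1T+\int_\R|w_T'(t)|\,dt+\int_{|t|\ge t_0}\frac{w_T(t)}{|t|}\,dt\ll\frac{\log T}T .\qedhere$$
\end{proof}

\section{The Gap Problem at a finite height}

\subsection{Spectral gaps and subharmonic functions}\label{sSub}

Let $u$ be holomorphic near the closed half-plane $\sigma\ge1/2$. Suppose that $e^{Ls}u(s)$ grows at most polynomially in this half-plane. Then the boundary function of $u$ contains only frequencies $e^{-i\lambda t}$ with $\lambda\ge L$, and we say that $u$ has a \emph{spectral gap of length} $L$. The equivalence between gaps and exponential decay is classical, see \cite{Le, Ko}. It is used in this form in \cite[Section 4.1]{MP}.

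\ms\no We need two standard facts, see for instance \cite{Ko}. First, let $u\not\equiv0$ be holomorphic near $\sigma\ge1/2$, with $u(s)=O(|s|^N)$ there. Then $\log|u(\frac12+it)|$ is Poisson-summable and
\begin{equation}\label{ePJ}
\log|u(\tfrac12+y+it)|\le\int_\R w_y(t-\tau)\log|u(\tfrac12+i\tau)|\,d\tau,\qquad y>0 .
\end{equation}
Indeed, $u(s)/s^N$ is bounded and $s^{-N}$ is outer.

\ms\no Second, let $v$ be subharmonic near the strip $|\sigma-\frac12|\le y$, with $v\le O(\log(2+|t|))$ in the strip. Then
\begin{equation}\label{eStrip}
v(\tfrac12+it)\le\int_\R K_y(t-\tau)\,\frac{v(\frac12+y+i\tau)+v(\frac12-y+i\tau)}2\,d\tau ,
\end{equation}
where $K_y(t)=\bigl(2y\cosh\frac{\pi t}{2y}\bigr)^{-1}$ is an even probability density.

\ms\no Convolution with $w_y$ or $K_y$ changes $w_T$ very little. For $0<y\le1/4$ and $T\ge1$,
\begin{equation}\label{eKer}
K_y*w_T=(1+O(y/T))\,w_T,\qquad K_y*w_y*w_T=(1+O(y/T))\,w_T ,
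\end{equation}
pointwise and with absolute constants. To see the first relation, note that $|(\log w_T)'|\le1/T$. Hence $(K_y*w_T)/w_T$ lies between the two integrals $\int K_y(\tau)e^{\pm|\tau|/T}d\tau$. The second relation follows from the first, since $w_y*w_T=w_{T+y}=(1+O(y/T))w_T$.

\subsection{The gap inequality}\label{sGap}

A function with spectrum in $[0,L_0]$ cannot have a gap of length $L>L_0$ unless it vanishes. The next theorem is a stable version of this remark. In it, the growth of $f$ and $g$ across the critical line plays the role of the bandwidth.

\begin{theorem}\label{tGap}
Let $f\not\equiv0$ and $g$ be holomorphic in $\sigma>0$ and of at most polynomial growth in $\sigma\ge1/4$. Suppose that $f-g$ has a spectral gap of length $L>0$. Put $M=|f|+|g|$, and let
$$U(t)=\log M(\tfrac12+it),\qquad R(t)=\frac{|f-g|}{M}(\tfrac12+it).$$
Let $0<y\le1/4$, and let $h\ge0$ be a Poisson-summable function such that
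\begin{equation}\label{eBand}
M(\tfrac12-y+it)\le e^{h(t)}M(\tfrac12+y+it),\qquad t\in\R .
\end{equation}
Then for all $T\ge1$
$$\av{\log\bigl(e^{-Ly}+R\bigr)}\le-\frac{Ly-\av h}2+2+C\,\frac yT\av{h+|U|},$$
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
The function $U$ is Poisson-summable, because
$$\log|f(\tfrac12+it)|\le U(t)\le O(\log(2+|t|)).$$
Put $W=w_y*U$. We apply \eqref{ePJ} to $f$, to $g$ and to $e^{L(s-1/2)}(f-g)$. On the critical line each of the three is bounded in modulus by $e^{U}$. Therefore, at the point $\frac12+y+it$,
\begin{equation}\label{eThree}
|f|\le e^{W(t)},\qquad |g|\le e^{W(t)},\qquad |f-g|\le e^{-Ly+W(t)} .
\end{equation}

\ms\no Now consider
$$v=\log\bigl(|f-g|+e^{-Ly}|f|+e^{-Ly}|g|\bigr).$$
This is the logarithm of a sum of moduli of holomorphic functions, so it is subharmonic. By \eqref{eThree},
$$v(\tfrac12+y+it)\le\log3-Ly+W(t).$$
On the other side of the critical line we use $v\le\log(2M)$, then \eqref{eBand} and \eqref{eThree}. This gives
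$$v(\tfrac12-y+it)\le\log4+h(t)+W(t).$$
On the critical line, $v=U+\log(e^{-Ly}+R)$ almost everywhere. Since $\frac12\log12<2$, inequality \eqref{eStrip} yields
$$U+\log\bigl(e^{-Ly}+R\bigr)\le2-\frac{Ly}2+\frac12K_y*h+K_y*w_y*U .$$
Integrate this against $w_T$. By Fubini's theorem and \eqref{eKer},
$$\av{K_y*h}=(1+O(y/T))\av h,\qquad \av{K_y*w_y*U}=\av U+O(y/T)\av{|U|}.$$
The terms $\av U$ on the two sides cancel, and the statement follows.
\end{proof}

\begin{remark}
The cancellation of $\av U$ is what frees the argument from information on the size and the zeros of $f$ and $g$.

The gap does have to exceed the bandwidth. Take $f=1+e^{-L(s-1/2)}$ and $g=1$. Then \eqref{eBand} holds with $h=Ly+\log3$, while $R\ge1/3$ everywhere.
\end{remark}

\section{Applications to strong multiplicity one}

\subsection{Fourier gaps and Euler products}\label{sEuler}

The following lemma holds for every pair $F,G\in\SS$. Recall the functions $P_T$ and $\psi_T$ from \eqref{ePsi}.

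\begin{lemma}\label{lUpper}
Let $B>0$ and $T\ge2$ be such that $y=B/(D\log T)\le1/4$. Put
$$\Delta(t)=\bigl|P_T(\tfrac12-y+it)-P_T(\tfrac12+y+it)\bigr| .$$
Then
$$\av{\log\Bigl(e^{-B}+\frac{|\sin\psi_T|}2\Bigr)}\le-\frac B2\Bigl(1-\frac dD\Bigr)+C_1\Bigl(1+\av\Delta+\frac1T\av{|P_T(\tfrac12+it)|}\Bigr),$$
where $C_1$ does not depend on $B$ or $T$.
\end{lemma}

\begin{proof}
Choose $m$ so that (S2) holds for both functions, and put
$$f(s)=\Bigl(\frac{s-1}s\Bigr)^mF(s),\qquad g(s)=\Bigl(\frac{s-1}s\Bigr)^mG(s)\,e^{P_T(s)} .$$
For fixed $T$, both functions are holomorphic in $\sigma>0$ and of polynomial growth in $\sigma\ge1/4$. The factor $(s-1)/s$ has modulus one on the critical line. It is bounded above and below in the strip $1/4\le\sigma\le3/4$.

\ms\no Let $X=T^D$ and $L=\log X$, so that $Ly=B$. For $\sigma\ge2$ the function $g$ is bounded, and
$$\frac{f(s)}{g(s)}=\exp\sum_{n>X}\frac{b_F(n)-b_G(n)}{n^s}=1+O(X^{2-\sigma}).$$
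Hence $X^s(f-g)$ is bounded in $\sigma\ge2$. It grows at most polynomially in $1/2\le\sigma\le2$. Thus $f-g$ has a spectral gap of length $L$. The constants in these qualitative bounds depend on $T$, but they do not enter the conclusion of Theorem \ref{tGap}.

\ms\no By \eqref{eFE}, condition \eqref{eBand} holds with
$$h(t)=C_0+dy\log(2+|t|)+\Delta(t),$$
where $C_0\ge0$ depends only on $F$ and $G$. Since $y\log T=B/D$,
$$\av h=\frac{dB}D+\av\Delta+O(1).$$

\ms\no Next we estimate $\av{|U|}$. From above,
$$U(t)\le O(\log(2+|t|))+|P_T(\tfrac12+it)| .$$
From below, \eqref{ePJ} and (S4) give
$$\av U\ge\av{\log|f(\tfrac12+it)|}\ge\log|f(\tfrac12+T)|\ge-O(1).$$
Since $|U|=2\max(U,0)-U$, it follows that
$$\av{|U|}\ll\log T+\av{|P_T(\tfrac12+it)|}.$$
Also $\av h\ll\log T+\av\Delta$. Theorem \ref{tGap} now gives the stated bound with $R$ in place of $\frac12|\sin\psi_T|$.

\ms\no It remains to compare these two functions. By \eqref{eHardy}, at the point $\frac12+it$ we have
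$$|f-g|=|u_1-u_2e^{i\psi_T(t)}|,\qquad M=|u_1|+|u_2|,$$
with the real numbers $u_1=Z_F(t)$ and $u_2=Z_G(t)e^{\Re P_T(1/2+it)}$. Take the imaginary parts of $u_1-u_2e^{i\psi_T}$ and of $u_1e^{-i\psi_T}-u_2$. We obtain
$$|f-g|\ge\max(|u_1|,|u_2|)\,|\sin\psi_T| .$$
Hence $R\ge\frac12|\sin\psi_T|$ almost everywhere.
\end{proof}

\subsection{The distribution of the truncated shift}\label{sDist}

In this section we assume that $[c]_1<\infty$. We also assume that there is a sequence $\TT$ of numbers tending to infinity such that
\begin{equation}\label{eLong}
[c\,\one_{T<n\le T^D}]_D\to0\quad\text{as }T\to\infty,\ T\in\TT .
\end{equation}
All limits in $T$ are taken along $\TT$. The proof of the next lemma rests on the independence of the functions $p^{-it}$, as in the value distribution theory of Bohr and Jessen \cite{BJ}.

\begin{lemma}\label{lLower}
Under these assumptions, let $F\ne G$. Then for every $\eta>0$ there is $\delta\in(0,1]$ such that
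$$\limsup_{T\to\infty}\ \Pi_T\{t:\ |\sin\psi_T(t)|\le\delta\}\le\eta .$$
\end{lemma}

\begin{proof}
For each prime $p$ put
$$\varphi_p(\tau)=\Im\sum_{l\ge1}c_{p^l}e^{-il\tau}.$$
By (S4) we have $c_{p^l}\ll p^{-l(1/2-\nu)}$. So $\varphi_p$ is a real-analytic $2\pi$-periodic function. Since $F\neq G$, there is a prime $q$ for which $\varphi_q$ is not constant. For $k\ge1$ let
$$\e_k=\sup_{j\in\Z}\left|\frac1{2\pi}\int_0^{2\pi}e^{i(2k\varphi_q(\tau)-j\tau)}\,d\tau\right| .$$

\ms\no We claim that $\e_k\to0$. The function $\varphi_q''$ is real-analytic and not identically zero, so it has finitely many zeros in $[0,2\pi]$. Remove neighborhoods of these zeros of arbitrarily small total length. On each of the remaining intervals $|\varphi_q''|\ge r$ for some $r>0$. By van der Corput's second derivative test \cite[Lemma 4.4]{Ti}, the integral over each such interval is $O((kr)^{-1/2})$, uniformly in $j$. This proves the claim.

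\ms\no Next we show that for each fixed $k\ge1$
\begin{equation}\label{eChar}
\limsup_{T\to\infty}\left|\av{e^{2ik\psi_T}}\right|\le\e_k .
\end{equation}
Take $N\ge q$ and put $S_N(t)=\sum_{p\le N}\varphi_p(t\log p)$. Expand each factor $e^{2ik\varphi_p}$ in its Fourier series. We obtain an absolutely convergent expansion
$$e^{2ikS_N(t)}=\sum_{(j_p)}\Bigl(\prod_{p\le N}A_p(j_p)\Bigr)\exp\Bigl(it\sum_{p\le N}j_p\log p\Bigr),$$
where $A_p(j)$ is the $j$-th Fourier coefficient of $e^{2ik\varphi_p}$. By unique factorization, the frequencies $\sum j_p\log p$ are distinct. All $|A_p(j)|$ are at most $1$, and $|A_q(j)|\le\e_k$. So every coefficient of the expansion has modulus at most $\e_k$. Multiply the expansion by $e^{2ik\theta}$ and take the mean. By Lemma \ref{lPhase}, all terms except at most one tend to zero. By dominated convergence,
$$\limsup_{T\to\infty}\left|\av{e^{2ik(\theta+S_N)}}\right|\le\e_k .$$

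\ms\no The difference $\psi_T-\theta-S_N$ is the imaginary part of
$$\sum_{p>N}\ \sum_{p^l\le T^D}c_{p^l}p^{-ilt}\ -\ \sum_{p\le N}\ \sum_{p^l>T^D}c_{p^l}p^{-ilt}.$$
The second double sum tends to zero uniformly in $t$. To the first we apply \eqref{eSplit} and \eqref{eLong}. Thus
$$\limsup_{T\to\infty}\av{|\psi_T-\theta-S_N|}\le\sqrt5\,[c\,\one_{n>N}]_1 .$$
Consequently, the left-hand side of \eqref{eChar} is at most $\e_k+2k\sqrt5\,[c\,\one_{n>N}]_1$. Letting $N\to\infty$ proves \eqref{eChar}.

\ms\no Finally, let $K$ be a positive integer. If $|\sin\psi|\le1/K$, then $\psi$ lies within $\pi/(2K)$ of $\pi\Z$. In that case
$$\Bigl|\sum_{k=0}^{K-1}e^{2ik\psi}\Bigr|\ge\frac{2K}\pi .$$
Squaring, taking the mean and using \eqref{eChar}, we get
$$\limsup_{T\to\infty}\ \Pi_T\{|\sin\psi_T|\le1/K\}\le\frac{\pi^2}{4K}\Bigl(1+2\sum_{k=1}^{K-1}\e_k\Bigr).$$
The right-hand side tends to zero as $K\to\infty$. We take $\delta=1/K$ with $K$ large.
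\end{proof}

\subsection{The admissible uncertainty}\label{sMain}

We can now state the main result. Its conditions involve the coefficients at primes only.

\begin{theorem}\label{tMain}
Let $D>d\ge1$, and let $F,G\in\SS$ have degrees at most $d$. Put
$$J_j=[j^D,(j+1)^D),\qquad c_p=\frac{a_F(p)-a_G(p)}{\sqrt p}.$$
The following statements are equivalent.

\ms\no 1) $F=G$.

\ms\no 2) $\displaystyle\sum_{j\ge1}\Bigl(\sum_{p\in J_j}|c_p|\Bigr)^2<\infty$.

\ms\no 3) $\displaystyle\sum_p|c_p|^2<\infty$ \ and \ $\displaystyle\liminf_{T\to\infty}\ \sum_{j\ge1}\Bigl(\sum_{p\in J_j,\ T<p\le T^D}|c_p|\Bigr)^2=0$.
\end{theorem}

\begin{proof}
The implications 1)$\Rightarrow$2)$\Rightarrow$3) are immediate. Assume 3), and suppose that $F\ne G$. By Lemma \ref{lPowers}, the full sequence $c$ satisfies $[c]_1<\infty$, and \eqref{eLong} holds along some sequence $\TT$. All limits below are taken along $\TT$.

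\ms\no Fix $B>0$ and put $y=B/(D\log T)$. We first estimate the error terms in Lemma \ref{lUpper}. By \eqref{eSplit}, the means $\av{|P_T(\frac12+it)|}$ are bounded. Further,
$$\Delta(t)=\Bigl|\sum_{n\le T^D}c_n(n^y-n^{-y})\,n^{-it}\Bigr| .$$
For $n\le T^D$ we have $0\le n^y-n^{-y}\le e^B$. For each fixed $n$ this factor tends to zero as $T\to\infty$. By \eqref{eSplit},
$$\av\Delta\le\sqrt5\,\Bigl(\sum_{n\le T}|c_n|^2(n^y-n^{-y})^2\Bigr)^{1/2}+\sqrt5\,e^B\,[c\,\one_{T<n\le T^D}]_D .$$
The first term tends to zero by dominated convergence, and the second by \eqref{eLong}. Put $\eta=\frac14(1-d/D)>0$. Lemma \ref{lUpper} gives
\begin{equation}\label{eUp}
\limsup_{T\to\infty}\av{\log\Bigl(e^{-B}+\frac{|\sin\psi_T|}2\Bigr)}\le-2\eta B+C_1 .
\end{equation}

\ms\no Now choose $\delta$ for this $\eta$ by Lemma \ref{lLower}. It does not depend on $B$, because $\psi_T$ does not. The function under the mean in \eqref{eUp} is at least $-B$ everywhere. It is at least $\log(\delta/2)$ wherever $|\sin\psi_T|>\delta$. Hence
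$$\liminf_{T\to\infty}\av{\log\Bigl(e^{-B}+\frac{|\sin\psi_T|}2\Bigr)}\ge-\eta B+\log\frac\delta2 .$$
Together with \eqref{eUp}, this shows that $\eta B\le C_1+\log(2/\delta)$ for every $B>0$. This is impossible, so $F=G$.
\end{proof}

\subsection{Exceptional sets and approximate data}\label{sCor}

Our first corollary contains the strong multiplicity one conjecture. It is Theorem \ref{tSound} without the condition at the squares.

\begin{corollary}\label{cSMO}
Let $F,G\in\SS$. Suppose that $a_F(p)=a_G(p)$ for all but finitely many primes or, more generally, outside a set containing $O(x^{1/2-\delta})$ primes up to $x$, for some $\delta>0$. Then $F=G$.
\end{corollary}

\begin{proof}
By (S1) we have $c_p\ll p^{-1/2+\delta/2}$. Hence $\sum|c_p|<\infty$, and condition 2) of Theorem \ref{tMain} holds for every $D$.
\end{proof}

\no The next statement allows three kinds of uncertainty at once.

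\begin{corollary}\label{cThree}
Let $F,G\in\SS$ have degrees at most $d$, where $d\ge1$. Suppose that the set of primes with $a_F(p)\ne a_G(p)$ is a union $E_1\cup E_2\cup E_3$ with the following properties.

\ms\no 1) $\displaystyle\sum_{p\in E_1,\ p\le x}\frac{|a_F(p)-a_G(p)|}{\sqrt p}=o(\log\log x)$.

\ms\no 2) $\displaystyle\sum_{p\in E_2,\ p\le x}|a_F(p)-a_G(p)|^2\ll x^{\kappa}$ for some $\kappa<\dfrac1d$.

\ms\no 3) For some $0<\rho<\dfrac12+\dfrac1{2d}$, all pairs $p<p'$ in $E_3$ satisfy $p'-p\gg p^{1-\rho}$.

\ms\no Then $F=G$.
\end{corollary}

\begin{proof}
Choose $D>d$ so close to $d$ that $\kappa<1/D$ and $\rho<1/2+1/(2D)$. The interval $J_j$ has length $O(j^{D-1})$, and $j\asymp p^{1/D}$ for $p\in J_j$. By the Cauchy--Schwarz inequality,
$$[c\,\one_{E_2}]_D^2\ll\sum_{p\in E_2}p^{1-1/D}|c_p|^2=\sum_{p\in E_2}\frac{|a_F(p)-a_G(p)|^2}{p^{1/D}}<\infty .$$

\ms\no The set $E_3$ has $O(x^\rho)$ elements up to $x$, and $O(1+j^{D\rho-1})$ elements in $J_j$. Using (S1) and the Cauchy--Schwarz inequality again, we get
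$$[c\,\one_{E_3}]_D^2\ll\sum_{p\in E_3}\bigl(1+p^{\rho-1/D}\bigr)p^{-1+\e}.$$
This converges for small $\e$, since $\rho<1$ and $2\rho<1+1/D$.

\ms\no For $E_1$, the bound $c_p\ll p^{-1/4}$ and partial summation give $\sum_{p\in E_1}|c_p|^2<\infty$. Put $T_k=2^{D^k}$, so that $T_{k+1}=T_k^D$. By 1), the sum of $|c_p|$ over $p\in E_1$, $p\le T_k$, is $o(k)$. Therefore the sum over $p\in E_1\cap(T_k,T_k^D]$ tends to zero along a subsequence.

\ms\no By the triangle inequality, condition 3) of Theorem \ref{tMain} holds.
\end{proof}

\no In particular, $F=G$ as soon as
$$a_F(p)-a_G(p)\ll p^{-\frac12+\frac1{2d}-\e}$$
for some $\e>0$, outside a set containing $O(x^{1/2-\e})$ primes up to $x$. The set $E_3$ may consist, for instance, of all primes of the form $n^2+1$. It may also consist of all primes of the form $\lfloor n^r\rfloor$ with a fixed $r>2d/(d+1)$.

\begin{remark}
For $G=1$, the exponents in 2) and 3) match the known lower bound $1/2+1/(2d_F)$ for the abscissa of absolute convergence of $F\neq1$, see \cite{KP6}. That bound does not give Corollary \ref{cThree} when applied to $F-G$. Changing a single Euler factor can already make $a_F(n)-a_G(n)$ large for a positive proportion of all $n$.
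\end{remark}

\no The class $\SS$ is closed under multiplication and under conjugation of the coefficients. By Deligne's theorem, it contains the normalized $L$-functions of holomorphic newforms. Corollary \ref{cSMO} therefore has the following consequences.

\begin{corollary}
Let $F,G,H\in\SS$. In each statement below, the hypothesis is required only outside a set containing $O(x^{1/2-\delta})$ primes up to $x$, for some $\delta>0$.

\ms\no 1) If $a_F(p)=a_G(p)+a_H(p)$, then $F=GH$.

\ms\no 2) If $a_F(p)$ is real, then all coefficients of $F$ are real.

\ms\no 3) If $a_F(p)$ is the $p$-th normalized Hecke eigenvalue of a holomorphic newform, then $F$ is the $L$-function of that newform.
\end{corollary}

\no The analog of 3) for Dirichlet characters was obtained in \cite{So}, using the classification of the functions of degree one in $\SS$.

\section{Further Examples and Open Problems}

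\subsection{Problem 1: Borderline Euler products.}\label{P1}

The strict inequality $\nu<1/2$ in (S4) cannot be dropped, even from Corollary \ref{cSMO}.

\begin{example}
Let $F(s)=(1+2^{1/2-s})\zeta(s)$ and $G(s)=\zeta(s)$. The function $2^{s/2}(1+2^{1/2-s})$ is invariant under $s\mapsto1-s$. So $F$ satisfies (S1)--(S3), and it satisfies (S4) with $\nu=1/2$. The coefficients of $F$ and $G$ agree at all odd primes.

Here $c_{2^l}=(-1)^{l-1}/l$, so $[c]_D<\infty$, and the proof of Lemma \ref{lUpper} remains valid. What fails is Lemma \ref{lLower}. The function $\varphi_2(\tau)$ equals $-\tau/2$ on $(-\pi,\pi)$, and this linear term cancels $\theta$ modulo $\pi$.
\end{example}

\no Suppose that (S4) is assumed only with $\nu=1/2$, and that \eqref{eIntro} holds. Must $F/G$ be a finite Euler product?

\subsection{Problem 2: The exact size of uncertainty.}\label{P2}

For Schr\"odinger operators, \cite{MP} determines the size of uncertainty exactly. Theorem \ref{tMain} gives only a sufficient condition for uniqueness, and we make no claim that its exponents are optimal within $\SS$.

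\ms\no The condition $D>d$ expresses that the gap is longer than the band, and our method stops there. For an arbitrary exceptional set the method also stops at the exponent $1/2$ when $d\ge2$. The reason is that about $\sqrt x$ exceptional primes in one interval $J_j$ near $x$ can contribute a term of size one to \eqref{eIntro}. Can the spacing condition in part 3) of Corollary \ref{cThree} be replaced by the counting bound $O(x^\rho)$, for some $\rho>1/2$ depending on $d$?

\subsection{Problem 3: Finite ranges of primes.}\label{P3}

Suppose that $F\ne G$ and $\sum|c_p|^2<\infty$. By Theorem \ref{tMain}, for every large $T$ the interval $(T,T^D]$ contains a prime with $a_F(p)\ne a_G(p)$. It would be interesting to obtain such a statement, perhaps with a larger exponent, when $\sum|c_p|^2$ diverges. Lemma \ref{lUpper} is available for all pairs. One would have to control its error term $\av\Delta$, and to prove a version of Lemma \ref{lLower} for truncated shifts of unbounded variance.

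\end{document}
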